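\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\mK}{\mathcal K}
\newcommand{\mR}{\mathcal R}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mH}{\mathcal H}
\newcommand{\mI}{\mathcal I}
\newcommand{\bk}{\mathbf k}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lm}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm i}
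\newcommand{\dist}{\operatorname{dist}}

\title{Universal dynamics for the Kirchhoff equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the unforced Kirchhoff equation, on any torus, closed manifold or bounded domain, is dynamically universal. Every symplectic map of a ball of any dimension is, up to an arbitrarily small $C^r$ error, an exact first return map of the flow, on every sufficiently low energy level. The equation and the domain are fixed, and only the initial data depend on the map. As a consequence, every uniformly hyperbolic system, conservative or not, is realized exactly and for all times by solutions with finitely many modes. On $\T^d$, $d\ge2$, these solutions are arbitrarily small in $H^{3/2}\times H^{1/2}$. The proof builds a network of phase-locked resonant triplets, which carries a normally hyperbolic manifold and acts on it as an arbitrary time-periodic force.
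\end{abstract}

\tableofcontents

\section{Introduction and main result}

The subject of this paper is the Kirchhoff equation
\begin{equation}\label{K}
\pa_{tt}u-m\Big(\int_\Omega|\nabla u|^2\,dx\Big)\Delta u=0
\end{equation}
for a real function $u(t,x)$. Here $\Omega$ is the torus $\T^d=(\R/2\pi\Z)^d$, $d\geq1$, or any other closed Riemannian manifold, or a bounded domain of $\R^d$ with Dirichlet conditions. The main example is the classical law $m(y)=1+y$. We allow any smooth $m$ such that
\begin{equation}\label{hyp}
m(0)=1,\qquad m'(0)\neq0,\qquad 2m''(0)\neq3m'(0)^2 .
\end{equation}
Equation \eqref{K} is Hamiltonian, with energy $\frac12\int(\pa_tu)^2+\frac12M(\int|\nabla u|^2)$, where $M(y)=\int_0^ym$. The span of any set of eigenfunctions of $\Delta$ is invariant.

The classical equation is globally well posed for analytic data \cite{Be}, and locally well posed in $H^{3/2}\times H^{1/2}$ \cite{AP}. Its small solutions have been studied by normal forms. Baldi and Haus showed that the resonant cubic terms do not move the Sobolev norms \cite{BH1}, whereas the quintic ones do, through triplets of frequencies one of which is the sum of the other two \cite{BH2}. Nonresonant data are stable over longer times \cite{BH3,LX}.

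Baldi, Giuliani, Guardia and Haus \cite{BGGH} pointed out how little is known about the long-time behavior, even for small data with finitely many modes. They found two triplets whose truncated normal form is a pair of coupled pendulums with a horseshoe. They deduced that some solutions of size $\e$ on $\T^d$ behave chaotically up to times of order $\e^{-3}\log\e^{-1}$. As in the earlier work \cite{GGMP} on wave and beam equations, the horseshoe belongs to the truncated system, and the equation follows it for a finite time.

More is known for special laws $m$. Ghisi and Gobbino \cite{GG} have designed a law, with two sharp peaks, for which two simple modes have transverse heteroclinic connections. At the other extreme, Pohozaev's law $m(y)=(1+by)^{-2}$ has infinitely many commuting integrals \cite{CKV,BHMP}, and its finite-mode restrictions on the circle are completely integrable \cite{BHMP}. This law gives equality in the last condition of \eqref{hyp}.

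We ask which dynamical systems occur inside \eqref{K} for a given law, such as the classical one. The answer is that all symplectic maps do, up to an arbitrarily small perturbation of the map.

Universality in this sense was developed in finite dimension by Turaev and his collaborators \cite{Tu,GTS,GT}. It has been found among steady Euler flows \cite{BFP} and in a family of models of celestial mechanics \cite{GM}. For evolution equations, wide classes of flows have been realized in parabolic equations \cite{Po}, nonlinear wave equations \cite{Ta1} and the Euler equations \cite{Ta2,To}. In these last four works the coefficients, the nonlinearity or the Riemannian manifold are chosen according to the flow to be realized. Here nothing is chosen except the initial data.

\subsection{Main result}

Let $\B_R$ be the closed ball of radius $R$ and center $0$ in $\R^{2n}$, with coordinates $z=(q,p)$. We write
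\[
\|(u,\pa_tu)\|_s^2:=\|(-\Delta)^{s/2}u\|_{L^2}^2+\|(-\Delta)^{(s-1)/2}\pa_tu\|_{L^2}^2,
\]
and we set $s_1:=3/2$, $s_2:=7/4$, and $s_d:=2$ for $d\geq3$.

\begin{theorem}\label{thm}
Assume \eqref{hyp}. Let $n,r\geq1$ be integers and let $\delta>0$. Let $f$ be a $C^\infty$ symplectic embedding of a neighborhood of $\B_1$ into $\R^{2n}$, and let $R>1$ be such that $f(\B_1)$ lies in the interior of $\B_R$.

Then, for every sufficiently small $E>0$, there exist a space $\mathcal V$ spanned by finitely many eigenfunctions, a $C^r$ embedding $\iota:\B_R\to\mathcal V\times\mathcal V$ into the level of energy $E$, and a $C^r$ symplectic map $\tilde f:\B_1\to\B_R$, with the following properties.
\begin{itemize}
\item[$(i)$] The flow of \eqref{K} is nowhere tangent to the disc $\iota(\B_R)$. The pull-back of the symplectic form by $\iota$ is a nonzero constant multiple of $dq\wedge dp$.
\item[$(ii)$] For every $z\in\B_1$, the solution of \eqref{K} with initial datum $\iota(z)$ returns to $\iota(\B_R)$, and its first return is at the point $\iota(\tilde f(z))$. The return time satisfies $|\mathcal T(z)/\mathcal T_0-1|<\delta$ for some constant $\mathcal T_0>0$.
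\item[$(iii)$] $\|\tilde f-f\|_{C^r(\B_1)}<\delta$.
\item[$(iv)$] The Sobolev norm displays the coordinate $p_1$: there are $\mathtt a,\mathtt b>0$ such that
\[
\big|\,\|\iota(q,p)\|_{3/2}^2-\mathtt a-\mathtt b\,p_1\big|<\delta\,\mathtt b\qquad\forall (q,p)\in\B_R .
\]
\end{itemize}
If $\Omega=\T^d$ and $s\in[1,s_d)$ is given, one can also require that
\begin{itemize}
\item[$(v)$] the solutions in $(ii)$ satisfy $\|(u,\pa_tu)(t)\|_s<\delta$ for $0\le t\le\mathcal T(z)$.
\end{itemize}
\end{theorem}

There is no error term in $(ii)$. Thus every orbit of $\tilde f$ that stays in $\B_1$ describes a solution of \eqref{K} for all times, and structurally stable systems are reproduced exactly.

\begin{corollary}\label{cor:hyp}
Let $g$ be a smooth diffeomorphism of a closed manifold, not necessarily conservative, and let $\Theta$ be a compact hyperbolic set of $g$. Every sufficiently low energy level of \eqref{K} contains a compact invariant set of finite-mode solutions, on which the flow is topologically conjugate to a suspension of $g|_\Theta$ with continuous roof function. On $\T^d$ this set can be taken in any given neighborhood of $0$ for the norm $\|\cdot\|_s$, $1\le s<s_d$.
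\end{corollary}

For instance, Kirchhoff's string with fixed ends contains every Anosov diffeomorphism and the Smale--Williams solenoid. The simplest horseshoe already gives the following.

\begin{corollary}\label{cor:chaos}
For every sufficiently small $E>0$ the following hold.
\begin{itemize}
\item[$(a)$] There are $\mathtt a,\mathtt c,\mathcal T_0>0$ such that, for every sequence $(\varsigma_j)\in\{-1,1\}^\Z$, some global finite-mode solution of energy $E$ satisfies
\[
\varsigma_j\big(\|(u,\pa_tu)(t_j)\|_{3/2}^2-\mathtt a\big)\geq\mathtt c\qquad\forall j\in\Z,
\]
at times $t_j$ with $\mathcal T_0/2\leq t_{j+1}-t_j\leq2\mathcal T_0$.
\item[$(b)$] The level of energy $E$ contains compact invariant sets of finite-mode solutions with arbitrarily large topological entropy.
\end{itemize}
\end{corollary}

\begin{remark}
Theorem \ref{thm} is not limited to hyperbolic behavior. Any property that holds on a nonempty $C^r$-open set of symplectic embeddings of a ball, around a smooth one, holds for a return map of \eqref{K}. Examples are KAM tori of any dimension, persistent homoclinic tangencies, symplectic blenders, and their coexistence.
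\end{remark}

\begin{remark}
The regime differs from that of \cite{BGGH}, where the Fourier support is fixed as the amplitude tends to zero. We use about $\log E^{-1}$ modes, whose frequencies grow as $E\to0$. This is the reason for the restriction $s<s_d$. For $d\geq2$ the solutions are small in $H^{3/2}\times H^{1/2}$, the norm used in \cite{BGGH}. For $d=1$ we obtain smallness only in the weaker Sobolev norms. We do not know whether $(v)$ can hold for all $s$.
\end{remark}

\subsection{Main ideas of the proof}

From \cite{BH2,BGGH} we take the fact that a resonant triplet behaves like a pendulum. In a fixed resonant cluster the normal form has more first integrals than the equation. They produce neutral directions, so a horseshoe of the normal form is not a hyperbolic set of the full energy level, and structural stability does not apply. Our construction removes all unwanted neutral directions. It has four steps.
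\begin{enumerate}
\item We compute a normal form, with estimates that allow the number of modes to grow like $\log E^{-1}$ (Section \ref{sec:nf}).
\item A pendulum resting at its unstable equilibrium imposes a relation $\theta_1+\theta_2=\theta_3$ on three phases, in a normally hyperbolic way. We use such relations to lock all phases but $n$ to a single fast angle. The locking runs along periodic orbits of the doubling map and works like a frequency divider: about $P$ modes turn the fast angle into one that is $2^P$ times slower (Section \ref{sec:net}).
\item Further, weaker triplets couple this slow angle to the $n$ free phases. Each contributes one Fourier coefficient of a time-periodic potential, and amplitudes and phases can be chosen to produce any potential (Section \ref{sec:eff}). By a theorem of Turaev, such potentials are enough to approximate $f$ (Section \ref{sec:newton}).
\item The locked states survive in the full equation as an invariant manifold. The action conjugate to the fast angle is fixed by conservation of energy, which is exact. What remains is a map in dimension $2n$ (Section \ref{sec:inv}).
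\end{enumerate}

\section{Effective dynamics on finitely many modes}\label{sec:nf}

The construction depends on a large integer $P$ and on a number $\mu$. We set
\begin{equation}\label{par}
G:=2^P-1,\qquad\nu:=1/G,\qquad \exp(-\sqrt P)\leq\mu\leq4\exp(-\sqrt P),\qquad\e:=(\nu/\mu)^{2/3}.
\end{equation}
Thus $\nu=\mu\e^{3/2}$, and $P^C\mu\to0$, $\mu^{-C}\e\to0$ as $P\to\infty$, for every $C$. We also set
\[
A:=\frac{m'(0)}4,\qquad B:=\frac{m''(0)}{12},\qquad
\kappa:=B-2A^2=\frac{2m''(0)-3m'(0)^2}{24},\qquad a_*:=\Big|\frac{3A\kappa}4\Big|^{-1/3}.
\]
By \eqref{hyp}, $A\kappa\neq0$.

\medskip\noindent\textbf{Notation.} All statements are for $P$ large enough, and constants $c,C>0$ are independent of $P$ and $\mu$. We write $F=O(y)$ if $|F|\leq P^Cy$; \emph{thus $O(\cdot)$ ignores powers of $P$}. If $F$ is a function on phase space, the same bound is required of its derivatives of each fixed order in the phase space variables, with $C$ depending on the order. The symbol $o(1)$ has its usual meaning as $P\to\infty$.

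\subsection{Action-angle variables}

Let $\mK$ be a set of $N\leq CP$ indices, called modes. Let $\psi_k$, $k\in\mK$, be real orthonormal eigenfunctions with $-\Delta\psi_k=(\Lambda\lm_k)^2\psi_k$, where $\Lambda,\lm_k>0$. For $u=\sum u_k\psi_k$ we put
\begin{equation}\label{aa}
\Lambda\lm_ku_k=\sqrt{2\e e_k}\,\cos(\theta_k/2),\qquad
\pa_tu_k=-\sqrt{2\e e_k}\,\sin(\theta_k/2),
\end{equation}
with $e_k>0$ and $\theta_k\in\R/4\pi\Z$. Then $\int|\nabla u|^2=\e(S+X)$, where
\[
S:=\sum e_k,\qquad X:=\sum e_k\cos\theta_k .
\]
The symplectic form is $\frac\e{2\Lambda}\sum\lm_k^{-1}d\theta_k\wedge de_k$, and the energy is $\e H$, where
\[
H=S+\frac{M(\e(S+X))-\e(S+X)}{2\e}=S+\e A(S+X)^2+\e^2B(S+X)^3+O(\e^3)
\]
for $|e_k|\leq3a_*$. Note that $H$ is smooth across $e_k=0$. In the time $2\Lambda t$, equation \eqref{K} is the Hamiltonian system of $H$ for the bracket
\[
\{F_1,F_2\}=\sum\lm_k(\pa_{\theta_k}F_1\,\pa_{e_k}F_2-\pa_{e_k}F_1\,\pa_{\theta_k}F_2).
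\]
Moreover
\begin{equation}\label{norm}
\|(u,\pa_tu)\|_s^2=2\e\sum(\Lambda\lm_k)^{2s-2}e_k .
\end{equation}

\subsection{A partial normal form}

For an ordered triplet $\bk=(k_1,k_2,k_3)\in\mK^3$ and a vector $\xi\in\R^\mK$ we write
\[
\xi[\bk]:=\xi_{k_1}+\xi_{k_2}-\xi_{k_3},\qquad \xi^\bk:=\xi_{k_1}\xi_{k_2}\xi_{k_3}.
\]
Suppose that we are given reference frequencies $\om_k\in[c,4]$ and a set $\mR\subset\mK^3$ such that
\begin{equation}\label{sep}
\begin{gathered}
|\om_k-\om_{k'}|\geq P^{-4}\quad(k\neq k'),\\
|\om[\bk]|\leq C\nu\quad(\bk\in\mR),\qquad|\om[\bk]|\geq P^{-4}\quad(\bk\notin\mR).
\end{gathered}
\end{equation}
For the classical law, the resonant terms in the next lemma were computed in other variables in \cite{BH2}. The vanishing of $\kappa$ for Pohozaev's law agrees with the cancellation found in \cite{HM}.

\begin{lemma}\label{lem:nf}
Assume \eqref{sep} and $\lm=\om+O(\e)$. On $\{|e_k|<2a_*\ \forall k\}$ there is a symplectic change of variables $\Phi=\mathrm{id}+O(\e)$, commuting with the translations of $\theta$ by $2\pi\Z^\mK$, such that
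\[
H\circ\Phi=Z(e)+\frac{3\kappa}4\,\e^2\sum_{\bk\in\mR}e^\bk\cos\theta[\bk]+O(\e^3),
\]
where
\[
Z(e)=S+\e A\Big(S^2+\frac12\sum e_k^2\Big)+\e^2Z_3(e)
\]
and $Z_3$ is a cubic polynomial whose coefficients are $O(1)$ and continuous in $\lm$.
\end{lemma}

\begin{proof}
Introduce signed indices, with $\lm_{-k}=-\lm_k$, $\theta_{-k}=-\theta_k$, $e_{-k}=e_k$, and let $b_k:=\frac12e_k\exp(\ii\theta_k)$. In this proof, sums involving the $b_k$ run over signed indices, so that $X=\sum b_k$. We have $b_kb_{-k}=e_k^2/4$, and the only nonzero brackets among these functions are
\[
\{b_k,e_k\}=\ii\lm_kb_k,\qquad\{b_k,b_{-k}\}=\tfrac\ii2\lm_ke_k .
\]
Let $\mD:=\{\cdot,S\}=\lm\cdot\pa_\theta$. The average of $H_2:=A(S+X)^2$ over the angles is $Z_2:=A(S^2+\frac12\sum_{\mK}e_k^2)$. The equation $\mD F=H_2-Z_2$ is solved by
\[
F:=A(2SX_1+X_2),\qquad X_1:=\sum\frac{b_k}{\ii\lm_k},\qquad X_2:=\sum_{j\neq-k}\frac{b_jb_k}{\ii(\lm_j+\lm_k)},
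\]
and $F=O(1)$ by \eqref{sep}. The time-$\e$ flow of $F$ transforms $H$ into
\[
S+\e Z_2+\e^2H_3+O(\e^3),\qquad H_3:=B(S+X)^3+\tfrac12\{H_2+Z_2,F\}.
\]
The function $H_3$ is a cubic polynomial in $(e,b)$ with $O(1)$ coefficients. By \eqref{sep}, each of its harmonics has a divisor at least $P^{-4}/2$, except for the constant one and for $\exp(\pm\ii\theta[\bk])$, $\bk\in\mR$. We remove the former harmonics by the time-$\e^2$ flow of a second $O(1)$ Hamiltonian, and we call $Z_3$ the average of $H_3$.

It remains to compute the resonant terms. They are harmonics of length three, so cubic monomials containing a factor $e_k$ do not contribute. Modulo such monomials,
\[
\{H_2+Z_2,F\}\equiv A^2\big(2X\{S,X_2\}+2X_1\{X^2,S\}\big)\equiv A^2\big(-2X^3+4XX_1\mD X\big).
\]
Hence $H_3\equiv\sum_{i,j,k}(B-A^2+2A^2\lm_k/\lm_j)\,b_ib_jb_k$. After symmetrization the coefficient is
\[
B-2A^2+\frac{A^2}3(\lm_i+\lm_j+\lm_k)\Big(\frac1{\lm_i}+\frac1{\lm_j}+\frac1{\lm_k}\Big),
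\]
which equals $\kappa+O(\e)$ on the resonant terms. Each $\bk\in\mR$ accounts for three ordered signed triplets, according to the position of $-k_3$, and for their three opposites. These six monomials add up to $\frac34e^\bk\cos\theta[\bk]$.
\end{proof}

\section{A network of resonant triplets}\label{sec:net}

\subsection{The modes}

Fix an integer $D\geq1$, independent of $P$, and let
\[
\mathcal N:=\{v\in\N_0^n:1\leq v_1+\dots+v_n\leq D\},\qquad\mI:=\mathcal N\times\{-D,\dots,D\}.
\]
The reference frequencies depend on parameters
\begin{equation}\label{gb}
\gamma_j\in\nu\Z\cap\Big[\frac1{4D},\frac1{2D}\Big]\quad(1\le j\le n),\qquad
\beta_h\in\nu\Z\cap\Big[\frac1{16D},\frac1{8D}\Big]\quad(h\in\mI).
\end{equation}
The set $\mK$ consists of the following modes.
\begin{itemize}
\item The \emph{clock} $o$, with $\om_o:=1$.
\item The \emph{nodes} $v\in\mathcal N$, with $\om_v:=v\cdot\gamma$.
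\item Two \emph{drivers} $(h,0)$, $(h,1)$ for each $h=(v,l)\in\mI$, with
\[
\om_{(h,0)}:=\beta_h,\qquad\om_{(h,1)}:=v\cdot\gamma-\beta_h-l\nu .
\]
\item For each driver $\alpha$, the \emph{ring modes} $(\alpha,i,j)$, $i\in\Z/P\Z$, $j\in\{1,2,3\}$, with
\[
\om_{(\alpha,i,j)}:=\operatorname{frac}(2^i\om_\alpha)+j .
\]
\end{itemize}
The fractional part depends only on $i$ modulo $P$, because $(2^P-1)\om_\alpha\in\Z$. All frequencies belong to $\nu\Z$. Those of nodes and drivers lie in $[\frac1{16D},\frac12]$, and the others in $[1,4]$. There are $6|\mI|P$ ring modes, and the number of other modes does not depend on $P$.

A driver together with its ring modes is called a \emph{family}. The \emph{level} of $(\alpha,i,j)$ is $i$, and all other modes have level $0$. A triplet $\bk$ is called \emph{rigid} if $\om[\bk]=0$ and, up to exchanging $k_1$ and $k_2$, one of the following holds:
\begin{itemize}
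\item[(R1)] $\bk=(v,v',v+v')$ consists of three nodes;
\item[(R2)] $k_1=o$, and $k_2,k_3$ have the same family and the same level;
\item[(R3)] the three modes are in one family, with levels $i,i,i+1$.
\end{itemize}
It is called \emph{soft} if $\{k_1,k_2\}=\{(h,0),(h,1)\}$ and $k_3=v$, for some $h=(v,l)$. In that case $\om[\bk]=-l\nu$. Let $\mR_0$ be the set of rigid triplets, and $\mR$ the set of rigid or soft ones.

\subsection{Absence of other resonances}

\begin{lemma}\label{lem:net}
The parameters \eqref{gb} can be chosen so that \eqref{sep} holds.
\end{lemma}

\begin{proof}
Choose them independently and uniformly at random. Each has at least $G/(20D)$ possible values. We attach to each mode an integer linear form $\ell_k$ in the variables $(\gamma,\beta)$. We set $\ell_o=0$ and $\ell_v=v\cdot\gamma$. For $h=(v,l)$, we set $\ell_k=\beta_h$ on the family of $(h,0)$ and $\ell_k=v\cdot\gamma-\beta_h$ on the family of $(h,1)$. If $i\geq0$ is any integer representing the level of $k$, then $\om_k\equiv2^i\ell_k(\gamma,\beta)$ modulo $1$, up to a constant independent of $(\gamma,\beta)$.

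Consider one of the at most $2N^3$ combinations $\sum\pm\om_{k_j}$ in \eqref{sep}. It involves at most three levels, so they have representatives $i_0+i_j$ with $i_0\geq0$ and $0\leq i_j\leq2P/3$. Equal levels have equal representatives. Put $\ell:=\sum\pm2^{i_j}\ell_{k_j}$. Modulo $1$, the combination is $2^{i_0}\ell(\gamma,\beta)$ plus a constant.

Suppose first that $\ell\neq0$. Some variable $y$ then has an integer coefficient $b$ with $0<|b|\leq3D\,2^{2P/3}$. As $y$ runs over $\nu\Z/\Z$, the number $2^{i_0}by$ is equidistributed on a subgroup of $\R/\Z$ of order $G/\gcd(b,G)\geq G/|b|\geq P^4$. An arc of length $2P^{-4}$ contains a proportion at most $3P^{-4}$ of this subgroup. Conditioning on the other variables, we see that the combination has modulus less than $P^{-4}$ with probability at most $60DP^{-4}$. Since $N^3P^{-4}\to0$, we can fix parameters for which all combinations with $\ell\neq0$ have modulus at least $P^{-4}$.

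Suppose now that $\ell=0$. For a difference $\om_k-\om_{k'}$ with $k\neq k'$, this forces $k,k'$ to have the same family and level, and then the difference is a nonzero integer. For a triplet there are three cases.

\emph{The clock occurs.} If $k_3=o$, then $k_1=k_2=o$, since no two nonzero forms $\ell_k$ are negatively proportional; so $\om[\bk]=1$. Otherwise, say $k_1=o$. Then either $k_2=k_3$, or $k_2,k_3$ have the same family and level. Thus $\om[\bk]$ is an integer, and if it is zero then $\bk$ is of type (R2).

\emph{All three modes are nodes.} Then $\bk$ is of type (R1).

\emph{The clock does not occur, and some $\beta_h$ appears in one of the forms.} Since $\beta_h$ cancels, at least two modes lie in the two families of $h$. The third is either in these families too, or a node.
If it is in these families, the linear independence of $\beta_h$ and $v\cdot\gamma-\beta_h$ forces all three modes into one family, with $2^{i_1}+2^{i_2}=2^{i_3}$. Thus $i_1=i_2=i_3-1$ and $\om[\bk]$ is an integer. If it is zero, $\bk$ is of type (R3).
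If the third mode is a node, the other two cannot be in the same family, for they would cancel completely and leave $\ell\neq0$. So they are in different families and carry the same sign: they are $k_1,k_2$, and $k_3$ is the node. If one of them is a ring mode, then $\om[\bk]\geq1/2$. If both are drivers, then all levels are $0$, so $k_3=v$ and $\bk$ is soft.
\end{proof}

For each $P$ we fix such parameters from now on.

\subsection{Rigidity}

Let $\mK':=\mK\setminus\{o\}$. A vector $\xi\in\R^{\mK'}$ is extended by $\xi_o=0$. Define $\Pi:\R^n\to\R^{\mK'}$ by $(\Pi\ph)_v=v\cdot\ph$ on the nodes, and $(\Pi\ph)_k=0$ on all other modes. Let $\mC:=\Pi\R^n$.

\begin{lemma}\label{lem:rigid}
If $\xi\in\mC$, then $\xi[\bk]=0$ for all $\bk\in\mR_0$. For every $\xi\in\R^{\mK'}$,
\[
\dist(\xi,\mC)\leq C\sqrt N\max_{\bk\in\mR_0}|\xi[\bk]| .
\]
\end{lemma}

\begin{proof}
The first claim is immediate. Let $\eta$ denote the maximum. By (R2), $|\xi_{(\alpha,i,j)}-\xi_{(\alpha,i,1)}|\leq2\eta$ and $|\xi_\alpha-\xi_{(\alpha,0,1)}|\leq\eta$. One has $2\om_{(\alpha,i,1)}=\om_{(\alpha,i+1,j)}$ for $j=2$ or $j=3$. Hence (R3) gives
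\[
|2\xi_{(\alpha,i,1)}-\xi_{(\alpha,i+1,1)}|\leq3\eta\qquad\forall i\in\Z/P\Z .
\]
Taking the index $i$ at which $|\xi_{(\alpha,i,1)}|$ is largest, we find that this largest value is at most $3\eta$. So $|\xi_k|\leq5\eta$ on every family. Finally, let $\ph_j$ be the value of $\xi$ at the node given by the $j$-th unit vector. By (R1) and induction, $|\xi_v-v\cdot\ph|\leq D\eta$ for every node $v$.
\end{proof}

\section{Universality for periodically forced particles}\label{sec:newton}

We use the following theorem of Turaev \cite{Tu}, in the form given by Berger and Turaev \cite[Section 1]{BT}.

\begin{theorem}\label{thm:Tu}
Every Hamiltonian diffeomorphism of $\R^{2n}$ can be approximated in $C^r$, on any compact set, by finite compositions of smooth vertical shears $(q,p)\mapsto(q,p-\nabla W(q))$ and horizontal shears $(q,p)\mapsto(q+\nabla W(p),p)$.
\end{theorem}

The map $f$ of Theorem \ref{thm} agrees on $\B_1$ with a compactly supported Hamiltonian diffeomorphism. Indeed, the maps $(f(yz)-f(0))/y$, $0<y\le1$, and the connectedness of the affine symplectic group give a smooth path of symplectic embeddings of a slightly larger ball, from the inclusion to $f$; one then cuts off its generating Hamiltonian. From now on $f$ denotes this extension.

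\begin{proposition}\label{prop:V}
There is a real function $V(q,\s)$, polynomial in $q\in\R^n$ and a $2\pi$-periodic trigonometric polynomial in $\s$, with the following property. The solutions of
\begin{equation}\label{newton}
\frac{dq}{d\s}=p,\qquad\frac{dp}{d\s}=-\nabla_qV(q,\s)
\end{equation}
starting in $\B_2$ exist for $0\leq\s\leq4\pi$, and the time-$4\pi$ map $f_V$ is as close to $f$ in $C^r(\B_2)$ as we wish.
\end{proposition}

\begin{proof}
We first extract a square root. Let $\B'\supset\B_2$ be a ball containing the support of $f$. Choose $z_0$ so that the Hamiltonian involution $\mathsf S(z)=2z_0-z$ moves $\B'$ off itself. Then $g:=\mathsf S\circ f$ satisfies $g\circ g=f$ on $\B'$. It is therefore enough to approximate $g$, on a large ball, by the time-$2\pi$ map of \eqref{newton}.

By Theorem \ref{thm:Tu} and polynomial approximation, we may replace $g$ by a product of polynomial shears, of which $j\geq1$ are horizontal. For $y>0$, consider the free motion $\mathsf D_y(q,p)=(q+yp,p)$ and the vertical shear $\mathsf K_y(q,p)=(q,p-q/y)$. The map
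\[
\mathsf J_y:=\mathsf K_y\mathsf D_y\mathsf K_y:(q,p)\mapsto(yp,-q/y)
\]
has order four. Every polynomial horizontal shear has the form $\mathsf J_y^3\mathsf K\mathsf J_y$, with $\mathsf K$ a polynomial vertical shear. Taking $4jy=2\pi$, we have written $g$ as a product of vertical shears and of free motions of total duration $2\pi$.

As $\eta\to0$, the time-$\eta$ map of $\frac12|p|^2+\eta^{-1}W(q)$ converges to the vertical shear of $W$, in $C^r$ on compact sets. We replace each vertical shear by such a pulse, and shorten the free motions to keep the total duration. This gives a potential $\sum_i\alpha_i(\s)W_i(q)$ with finitely many step functions $\alpha_i$. Finally we approximate the $\alpha_i$ in $L^1(0,2\pi)$ by trigonometric polynomials. By Gronwall's inequality for the equation and its variational equations, the time-$2\pi$ map changes arbitrarily little in $C^r$ on the given ball.
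\end{proof}

We fix $V$ such that $\|f_V-f\|_{C^r(\B_2)}<\delta/2$ and $f_V(\B_1)$ lies in the interior of $\B_R$. In Section \ref{sec:net} we take $D\geq1$ at least as large as the degrees of $V$ in $q$ and in $\s$.

\section{The effective system of the network}\label{sec:eff}

\subsection{The kinetic energy}

Let $Q$ be the positive matrix on $\R^{\mK'}$ defined by
\[
QY\cdot Y=\sum_{\mK'}\om_k^2Y_k^2+\Big(\sum_{\mK'}\om_kY_k\Big)^2,
\]
and let $|\xi|_*^2:=Q^{-1}\xi\cdot\xi$. One has $|\xi|_*\leq16D|\xi|$ and $\|Q\|=O(1)$. A vector $\xi\in\mC$ is supported on a fixed number of modes, so $Q\xi\cdot\xi\leq C|\xi|^2$ and
\[
|\xi|^2\leq|\xi|_*(Q\xi\cdot\xi)^{1/2}\leq C|\xi|_*|\xi| .
\]
Hence there is a matrix $J\in GL(n,\R)$ such that
\begin{equation}\label{J}
|\Pi Jq|_*=|q|\quad\forall q\in\R^n,\qquad\|J\|+\|J^{-1}\|\leq C .
\end{equation}

We are free to multiply $J$ on the right by an orthogonal matrix, and we use this to prepare item $(iv)$. Let $\bar\om:=N^{-1}\sum_\mK\om_k$ and
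\[
\mathbf d:=\sum_{v\in\mathcal N}(1-\bar\om/\om_v)\,v .
\]
The mean frequency of the ring modes is at least $2$, so $\bar\om\geq1$. Since $\om_v\le1/2$, all coefficients in the sum are at most $-1$, and $|\mathbf d|\geq1$. We choose $J$ so that
\begin{equation}\label{d}
A^{-1}\,\mathbf d\cdot Jp=d_0\,p_1\quad\forall p\in\R^n,\qquad d_0\geq c .
\end{equation}
Finally, let $T$ be a linear isometry from the Euclidean space $\R^{N-1-n}$ onto the orthogonal complement of $\mC$ in $(\R^{\mK'},|\cdot|_*)$. In the Euclidean norm,
\begin{equation}\label{T}
\|T\|=O(1),\qquad\dist(Tx,\mC)\geq|x|/(16D).
\end{equation}

\subsection{Choice of the amplitudes and of the phases}

Let $\rho:=1/P$ and $\mathbf 1:=(1,\dots,1)$. Define coefficients $c_h^0$ by the polynomial identity in $\zeta\in\mathbb C^n$
\[
\rho^2\,V\Big(J^{-1}\frac{\zeta-\mathbf 1}{\ii\rho},\s\Big)=c^0(\s)+\sum_{h=(v,l)\in\mI}c^0_h\,\zeta^v\exp(\ii l\s).
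\]
They are $O(1)$. We can therefore choose $c_h\in\mathbb C$ with
\[
|c_h-c_h^0|\leq2P^{-3},\qquad|c_h|\geq P^{-3},\qquad\arg c_h\in2\pi\nu\Z .
\]
Put
\begin{equation}\label{U1}
U_1(\xi,\s):=\operatorname{Re}\sum_{h=(v,l)\in\mI}c_h\exp\big(\ii(\xi_v-\xi_{(h,0)}-\xi_{(h,1)}+l\s)\big).
\end{equation}
If $\zeta_j=\exp(\ii\rho(Jq)_j)$, then $J^{-1}(\zeta-\mathbf 1)/(\ii\rho)\to q$ with all derivatives on compact sets, by \eqref{J}. Also $\rho^{-2}|c_h-c_h^0|\to0$. Hence
\begin{equation}\label{conv}
\nabla_q\big[\rho^{-2}U_1(\rho\Pi Jq,\s)\big]\to\nabla_qV(q,\s)\qquad\text{as }P\to\infty,
\end{equation}
with all $q$-derivatives, uniformly for $q$ in compact sets and $\s\in\R$.

We define amplitudes by
\[
a_{(h,0)}:=\mu,\qquad a_{(h,1)}:=\mu|c_h|/2,\qquad a_k:=1\ \text{ if $k$ is not a driver}.
\]
Thus $\mu P^{-3}/2\leq a_k\leq1$. We define phases by
\[
\chi_{(h,0)}:=0,\qquad\chi_{(h,1)}:=-\arg c_h,\qquad\chi_{(\alpha,i,j)}:=2^i\chi_\alpha\quad(0\leq i<P),
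\]
and $\chi_k:=0$ for the clock and the nodes. Since $(2^P-1)\chi_\alpha\in2\pi\Z$, we have
\begin{equation}\label{chi}
\chi[\bk]\in2\pi\Z\qquad\forall\bk\in\mR_0 .
\end{equation}

\subsection{Choice of the eigenfunctions}

We first match the energy. Let $E_P(\mu):=\e a_*\sum_\mK a_k$ and $\mu_P:=\exp(-\sqrt P)$. The function $E_P$ is continuous, and $\sum a_k=(6|\mI|+o(1))P$. By \eqref{par},
\[
\frac{E_P(4\mu_P)}{E_P(\mu_P)}\to4^{-2/3},\qquad\frac{E_{P+1}(\mu_{P+1})}{E_P(\mu_P)}\to2^{-2/3}.
\]
So the ranges of consecutive functions $E_P$ overlap. For every small $E>0$ we can thus fix $P$ and $\mu$ with $E=E_P(\mu)$, and $P\to\infty$ as $E\to0$.

Let $\Gamma$ be the set of square roots of the positive eigenvalues of $-\Delta$. Weyl's law implies that $\dist(y,\Gamma)/y\to0$ as $y\to\infty$. Hence every sufficiently large $\Lambda_0$ satisfies
\begin{equation}\label{Lambda}
\dist(y,\Gamma)\leq\e\mu^{10}\Lambda_0\qquad\forall y\in[\Lambda_0/(20D),\,5\Lambda_0].
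\end{equation}
All the estimates below are uniform in the choice of such a $\Lambda_0$.

\begin{lemma}\label{lem:freq}
Assume \eqref{Lambda}. There exist $\Lambda=\Lambda_0(1+O(\e))$, distinct frequencies $\Lambda\lm_k\in\Gamma$ with $\lm=\om+O(\e)$, and a vector $e^*=a_*a+O(\mu^9)$, such that
\begin{equation}\label{match}
\lm_k\Big(1+\e A\Big(e_k^*+2\sum_je_j^*\Big)\Big)=\om_k\quad\forall k\in\mK,\qquad\e Z(e^*)=E .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lm_k^0:=\om_k/(1+\e Aa_*(a_k+2\sum_ja_j))$. Choose $\varpi_k\in\Gamma$ with $|\varpi_k/\Lambda_0-\lm_k^0|\leq\e\mu^{10}$. These numbers are distinct by \eqref{sep}. For $|\eta|\leq\mu^9$ put $\Lambda:=\Lambda_0(1+\e\eta)$ and $\lm_k:=\varpi_k/\Lambda$. The first condition in \eqref{match} is the linear system
\[
e_k^*+2\sum_je_j^*=\frac{\om_k/\lm_k-1}{\e A}=a_*\Big(a_k+2\sum_ja_j\Big)+\frac\eta A+O(\mu^{10}).
\]
Its matrix is symmetric, with eigenvalues $1$ and $2N+1$. Therefore
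\[
e_k^*=a_*a_k+\frac{\eta}{(2N+1)A}+O(\mu^{10}),\qquad
Z(e^*)=\frac E\e+\frac{N\eta}{(2N+1)A}+O(\mu^{10}).
\]
The quantity $Z(e^*)-E/\e$ is continuous in $\eta$ and has opposite signs at $\eta=\pm\mu^9$. We take $\eta$ at which it vanishes.
\end{proof}

We choose a normalized real eigenfunction $\psi_k$ for each frequency $\Lambda\lm_k$, and let $\mathcal V$ be their span. By Lemma \ref{lem:net}, Lemma \ref{lem:nf} applies.

\subsection{Reduction to the energy level}

Choose $\theta_*\in\{0,\pi\}$ with $A\kappa\cos\theta_*>0$, so that $\frac34A\kappa a_*^3\cos\theta_*=1$. In the normal form variables we substitute
\begin{equation}\label{change}
e_k=e_k^*+\frac{\e^{1/2}\mu}A\lm_kY_k,\qquad\theta_k=\theta_*+\om_k\tau+\chi_k+\xi_k,\qquad\xi_o=0 .
\end{equation}
Let $I:=\sum_\mK\om_kY_k$, and write $Y$ for $(Y_k)_{k\in\mK'}$. The symplectic form becomes
\begin{equation}\label{form}
\frac{\nu}{2\Lambda A}\,(d\tau\wedge dI+d\xi\wedge dY).
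\end{equation}
In the time $2\Lambda t$, the variables $(\tau,I,\xi,Y)$ obey the canonical equations of
\[
\mH:=\frac A{\e^{1/2}\mu}\big(H\circ\Phi-Z(e^*)\big),
\]
and the level of energy $E$ is $\{\mH=0\}$. We work in the region $|I|\leq1$, $|Y|\leq\mu^{-1}$. There $e=a_*a+O(\mu^9)$, both before and after applying $\Phi$. In particular all $e_k$ are positive, and \eqref{aa} is a valid chart.

\begin{lemma}\label{lem:red}
In this region $\pa_I\mH=1+o(1)$, and $\{\mH=0\}$ is a graph $I=-\nu K(\xi,Y,\s)$, where $\s:=\nu\tau$. The function $K$ is smooth and $2\pi$-periodic in $\s$. The orbits on $\{\mH=0\}$, parametrized by $\s$, are the solutions of the canonical equations of $K$. Moreover
\[
K=\tfrac12QY\cdot Y+\mu^{-2}U_0(\xi)+U_1(\xi,\s)+O(\mu^7),\qquad U_0(\xi):=\sum_{\bk\in\mR_0}a^\bk\cos\xi[\bk],
\]
where the estimate includes the derivatives in $(\xi,Y)$ and is uniform in $\s$.
\end{lemma}

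\begin{proof}
We insert \eqref{change} in Lemma \ref{lem:nf}. By \eqref{match}, the part $Z-\e^2Z_3$ contributes exactly
\[
I+\nu\Big(\sum_\mK\lm_kY_k\Big)^2+\frac\nu2\sum_\mK\lm_k^2Y_k^2 .
\]
Replacing $\lm$ by $\om$ here costs $O(\nu\mu^{-2}\e)$. The term $Z_3(e)-Z_3(e^*)$ and the remainder $O(\e^3)$ contribute $O(\nu\mu^{-2}\e^{1/2})$. Since $e=a_*a+O(\mu^9)$, the resonant terms contribute
\[
\nu\mu^{-2}\sum_{\bk\in\mR}a^\bk\cos\big(\om[\bk]\tau+\chi[\bk]+\xi[\bk]\big)+O(\nu\mu^7).
\]
By \eqref{chi}, the rigid triplets give $\nu\mu^{-2}U_0$. For each $h=(v,l)$ there are two soft triplets, with $a^\bk=\mu^2|c_h|/2$, $\om[\bk]=-l\nu$ and $\chi[\bk]=-\arg c_h$. Together the soft triplets give $\nu U_1(\xi,\nu\tau)$. As $Y_o=I-\sum_{\mK'}\om_kY_k$, we obtain
\[
\mH=I+\nu\Big[\tfrac32I^2-I\sum_{\mK'}\om_kY_k+\tfrac12QY\cdot Y+\mu^{-2}U_0+U_1+O(\mu^7)\Big].
\]
The bracket is $O(\mu^{-2})$. So $\pa_I\mH=1+O(\nu\mu^{-2})$, and $\mH=0$ has a unique solution $I=O(\nu\mu^{-2})$. Substituting it in the bracket gives the formula for $K$.

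On $\{\mH=0\}$ we have $d\xi/d\tau=\pa_Y\mH/\pa_I\mH=\nu\pa_YK$, and likewise $dY/d\tau=-\nu\pa_\xi K$. Finally, increasing $\s$ by $2\pi$ increases each $\theta_k$ by $2\pi G\om_k\in2\pi\Z$, which leaves $H\circ\Phi$ unchanged.
\end{proof}

Nothing has been truncated: $K$ describes exact solutions of \eqref{K}. Its remainder oscillates rapidly in $\s$, but we never need to estimate a $\s$-derivative.

\section{Invariant manifold argument}\label{sec:inv}

\subsection{Tangential and normal variables}

Put
\begin{equation}\label{qx}
\xi=\rho(\Pi Jq+Tx),\qquad Y=\rho\,Q^{-1}(\Pi Jp+Ty).
\end{equation}
The map $(q,x)\mapsto\Pi Jq+Tx$ is an isometry onto $(\R^{\mK'},|\cdot|_*)$. Hence
\[
d\xi\wedge dY=\rho^2(dq\wedge dp+dx\wedge dy),\qquad QY\cdot Y=\rho^2(|p|^2+|y|^2).
\]
By Lemma \ref{lem:rigid}, $U_0$ does not depend on $q$. Let $L$ be the nonnegative symmetric matrix with
\[
|Lx|^2=\mu^{-2}\sum_{\bk\in\mR_0}a^\bk\,\big((Tx)[\bk]\big)^2 .
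\]
A rigid triplet contains at most one driver, counted with multiplicity, unless it has the form $(\alpha,\alpha,k_3)$. No triplet of the latter form is used in the proof of Lemma \ref{lem:rigid}. Thus all the triplets used there have $a^\bk\geq\mu P^{-3}/2$, and that proof and \eqref{T} give
\begin{equation}\label{L}
\|L^{-1}\|=O(\mu^{1/2}),\qquad\|L\|=O(\mu^{-1}).
\end{equation}
Up to an additive constant, the new Hamiltonian $\rho^{-2}K$ is
\begin{equation}\label{Kfinal}
\tfrac12|p|^2+\tfrac12|y|^2-\tfrac12|Lx|^2+W_4(x)+U(q,x,\s)+\widetilde K(q,p,x,y,\s).
\end{equation}
Here $U:=\rho^{-2}U_1=O(1)$ and $\widetilde K=O(\mu^7)$. The function $W_4$ collects the terms of order at least four in the cosines of $U_0$. Its $j$-th derivative at $x$ is bounded by $P^C\mu^{-2}|x|^{\max(4-j,0)}$.

Let $z=(q,p)$ and $w^\pm:=\mu^{-1/4}(y\pm Lx)$. Fix $R'>R+2$ such that the solutions of \eqref{newton} starting in $\B_2$ stay in $\B_{R'-1}$ for $0\le\s\le4\pi$.

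\begin{lemma}\label{lem:syst}
For $|z|\leq R'+1$ and $|w^\pm|\leq1$, the canonical equations of \eqref{Kfinal} have the form
\begin{equation}\label{syst}
\frac{dz}{d\s}=F^0(z,w,\s),\qquad\frac{dw^\pm}{d\s}=\pm Lw^\pm+F^\pm(z,w,\s),
\end{equation}
where $F^\pm=O(\mu^{-1/4})$ and $F^0=(p,-\nabla_qV(q,\s))+o(1)$. Both estimates include the derivatives of each fixed order in $(z,w)$.
\end{lemma}

\begin{proof}
By \eqref{L}, $x$ and $y$ are linear functions of $w=(w^+,w^-)$, of norms $O(\mu^{3/4})$ and $O(\mu^{1/4})$. In particular $|Y|\le\mu^{-1}$, and Lemma \ref{lem:red} applies. We have
\[
F^0=\big(p+\pa_p\widetilde K,\,-\pa_qU-\pa_q\widetilde K\big),\qquad
F^\pm=\mu^{-1/4}\big(-\nabla W_4-\pa_xU-\pa_x\widetilde K\pm L\pa_y\widetilde K\big).
\]
Since $\pa_qU(q,x,\s)=\pa_qU(q,0,\s)+O(\mu^{3/4})$, the claim on $F^0$ follows from \eqref{conv}. As a function of $w$, $\nabla W_4=O(\mu^{-2}\mu^{9/4})=O(\mu^{1/4})$. Also $L\pa_y\widetilde K=O(\mu^6)$. This gives the claim on $F^\pm$.
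\end{proof}

\subsection{Persistence of the locked states}

The next lemma is the classical Lyapunov--Perron construction. We include its proof because we need constants independent of the dimension of $w$. On the $(z,w^+,w^-)$ space we use the maximum of the three Euclidean norms.

\begin{lemma}\label{lem:LP}
Given an integer $k\geq1$ and $C_1\geq1$, there are $\vartheta_0,C_2>0$, depending only on $k$ and $C_1$, with the following property. Let $0<\vartheta\leq\vartheta_0$. Consider a smooth, globally defined system \eqref{syst}, $2\pi$-periodic in $\s$, with $L$ symmetric and $L\geq\vartheta^{-3}$. Suppose that the $(z,w)$-derivatives of orders $0,\dots,k+1$ of $F^0$ are bounded by $C_1$, and those of $F^\pm$ by $\vartheta^{-2}$. Then there is a continuous invariant graph $w=\Psi(z,\s)$, $2\pi$-periodic in $\s$, with $\|\Psi(\cdot,\s)\|_{C^k}\leq C_2\vartheta$ for all $\s$.
\end{lemma}

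\begin{proof}
The solutions with $z(\s_0)=z_0$ and $w$ bounded on $\R$ are the fixed points of the operator defined by the right-hand sides of
\begin{gather*}
z(\s)=z_0+\int_{\s_0}^\s F^0\,d\s',\\
w^+(\s)=-\int_\s^\infty\exp(L(\s-\s'))F^+\,d\s',\qquad
w^-(\s)=\int_{-\infty}^\s\exp(-L(\s-\s'))F^-\,d\s' .
\end{gather*}
Let $b:=2C_1$. For $1\le j\le k+1$, let $\mathcal B_j$ be the space of continuous curves with norm $\sup_\s\exp(-jb|\s-\s_0|)|(z,w)(\s)|$. On $\mathcal B_j$, the first component of the operator has Lipschitz constant at most $C_1/b=1/2$. The other two have Lipschitz constant at most $\vartheta^{-2}/(\vartheta^{-3}-jb)\leq2\vartheta\leq1/2$, if $\vartheta_0$ is small. So there is a unique fixed point in $\mathcal B_1$, and it satisfies $|w^\pm|\leq\vartheta$. Put $\Psi(z_0,\s_0):=w(\s_0)$. Invariance and periodicity follow from uniqueness.

Consider the Picard iterates starting from the constant curve $(z_0,0,0)$. They are continuous in $(z_0,\s_0)$, and their values at $\s_0$ converge uniformly, so $\Psi$ is continuous. Differentiate an iterate $j$ times in $z_0$, where $1\le j\le k+1$. The result is an operator of norm at most $1/2$ on $\mathcal B_j$, applied to the $j$-th derivative of the previous iterate, plus an inhomogeneous term. For $j=1$ this term is the derivative of $z_0$. For $j\geq2$ it is an integral of products of lower derivatives, whose orders add up to $j$. By induction on $j$, the $j$-th derivatives of all iterates are bounded in $\mathcal B_j$ by a constant depending only on $k$ and $C_1$. Their $w$-components carry the additional factor $2\vartheta$. Evaluating at $\s_0$ and using the Arzel\`a--Ascoli theorem, we get the $C^k$ bound on $\Psi$.
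\end{proof}

We multiply $F^0$ and $F^\pm$ by fixed cut-off functions of $|z|^2$, $|w^+|^2$, $|w^-|^2$, supported in the region of Lemma \ref{lem:syst} and equal to $1$ for $|z|\leq R'$, $|w^\pm|\leq1/2$. The derivatives of these cut-offs are bounded independently of the dimension. Take $k:=r+3$ and $\vartheta:=\mu^{1/7}$. By \eqref{L} and Lemma \ref{lem:syst}, the hypotheses of Lemma \ref{lem:LP} hold with $C_1$ independent of $P$, because $3/7<1/2$ and $2/7>1/4$.

We obtain a graph $\Psi$ that tends to $0$ in $C^{r+3}$. Its orbits solve the original system as long as $|z|\leq R'$. The vector field $F^0(z,\Psi(z,\s),\s)$ on the graph converges to that of \eqref{newton} in $C^{r+3}(\B_{R'})$, uniformly in $\s$. Hence the orbits on the graph that start from $\B_2$ remain in $\B_{R'}$ for $0\leq\s\leq4\pi$, and their time-$4\pi$ map $f_P$ satisfies
\begin{equation}\label{fP}
f_P\to f_V\quad\text{in }C^{r+1}(\B_2)\quad\text{as }P\to\infty .
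\end{equation}

\subsection{The return map of the Kirchhoff flow}

For $z\in\B_{R'}$, let $\iota_0(z)\in\mathcal V\times\mathcal V$ be the point with coordinates $\tau=0$, $z$, $w=\Psi(z,0)$, $I=-\nu K$. It is obtained through \eqref{qx}, \eqref{change}, the map $\Phi$, and \eqref{aa}. It has energy $E$. Over $\B_{R'}$ the graph satisfies $|\xi|=o(1)$, by \eqref{J} and $\rho\to0$. So reducing the angles modulo $4\pi$ identifies no two of these points, and $\iota_0$ is a $C^{r+3}$ embedding.

\begin{lemma}\label{lem:return}
For $z\in\B_2$, the solution of \eqref{K} with initial datum $\iota_0(z)$ first returns to $\iota_0(\B_{R'})$ at the point $\iota_0(f_P(z))$. The return time is $2\pi G\Lambda^{-1}(1+o(1))$.
\end{lemma}

\begin{proof}
When $\s=4\pi$ we have $\tau=4\pi G$, so $\om_k\tau\in4\pi\Z$ for every $k$. Since $\Psi$ and $K$ are periodic in $\s$, the solution is then at $\iota_0(f_P(z))$. The elapsed time follows from $d\tau/dt=2\Lambda\,\pa_I\mH$ and Lemma \ref{lem:red}.

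Suppose that the solution meets $\iota_0(\B_{R'})$ earlier. Comparing the angles $\theta_o$ in \eqref{change}, we find $\tau=4\pi j$ for an integer $j$ with $0<j<G$. Comparing the angles of the ring modes and using $|\xi|=o(1)$, we get
\[
\dist(2^ij\om_\alpha,\Z)<1/4
\]
for every $i\geq0$ and every driver $\alpha$. In this range, doubling a number doubles its distance from $\Z$. Hence $j\om_\alpha\in\Z$ for every driver. The sums $\om_{(h,0)}+\om_{(h,1)}$ for $h=(v,0)$ and $h=(v,1)$ differ by $\nu$. Thus $j\nu\in\Z$, which contradicts $0<j<G$.
\end{proof}

\begin{lemma}\label{lem:norm}
There are $\mathtt a,\mathtt b>0$ such that $\|\iota_0(q,p)\|_{3/2}^2=\mathtt a+\mathtt b\,(p_1+o(1))$, uniformly on $\B_{R'}$.
\end{lemma}

\begin{proof}
Let $\mathtt a:=2\e\Lambda\sum\lm_ke_k^*$. By \eqref{norm}, \eqref{change} and $\Phi=\mathrm{id}+O(\e)$,
\[
\|\iota_0(z)\|_{3/2}^2=\mathtt a+\frac{2\Lambda\nu}A\Big(\sum_\mK\om_k^2Y_k+O(\mu)\Big).
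\]
We have $\sum_\mK\om_k^2Y_k=I+\sum_{\mK'}(\om_k^2-\om_k)Y_k$, with $I=O(\nu\mu^{-2})$. A direct computation shows that $Q$ maps the vector $(1-\bar\om/\om_k)_{k\in\mK'}$ to $(\om_k^2-\om_k)_{k\in\mK'}$. Using \eqref{qx} and $y=O(\mu^{1/4})$, we get
\[
\sum_\mK\om_k^2Y_k=\rho\,\mathbf d\cdot Jp+O(\mu^{1/4}).
\]
By \eqref{d}, the claim holds with $\mathtt b:=2\Lambda\nu\rho d_0$.
\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $E$ be small, so that $P$ is large. The flow is nowhere tangent to $\iota_0(\B_{R'})$, because $\tau=0$ on this disc and $d\tau/dt>0$.

By \eqref{form} and \eqref{qx}, the pull-back of the symplectic form by $\iota_0$ is a nonzero constant times $\Omega_0+d\alpha$. Here $\Omega_0:=dq\wedge dp$, and $\alpha$ is the restriction of $x\cdot dy$ to the graph of $\Psi(\cdot,0)$, so that $\alpha\to0$ in $C^{r+2}$. The map $f_P$ preserves $\Omega_0+d\alpha$, being the restriction of a Hamiltonian flow map. We correct the form by Moser's argument. The vector fields $\mathsf X_\eta$ defined by $(\Omega_0+\eta\,d\alpha)(\mathsf X_\eta,\cdot)=-\alpha$, $0\leq\eta\leq1$, tend to $0$ in $C^{r+1}$. Their time-one map $\Xi$ tends to the identity in $C^{r+1}(\B_{R+1})$, and $\Xi^*(\Omega_0+d\alpha)=\Omega_0$.

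Set
\[
\iota:=\iota_0\circ\Xi|_{\B_R},\qquad\tilde f:=\Xi^{-1}\circ f_P\circ\Xi|_{\B_1}.
\]
Then $\tilde f$ is symplectic and $(i)$ holds. By \eqref{fP}, $\tilde f\to f_V$ in $C^r(\B_1)$. By the choice of $V$, for large $P$ we have $\tilde f(\B_1)\subset\B_R$ and $(iii)$. Items $(ii)$ and $(iv)$ follow from Lemmas \ref{lem:return} and \ref{lem:norm}, with $\mathcal T_0=2\pi G/\Lambda$.

Let now $\Omega=\T^d$. We claim that $\dist(y,\Gamma)\leq Cy^{3-2s_d}$ for $y\geq1$. For $d=1$ this is clear. For $d=2$, subtracting the largest possible square twice shows that $y^2$ is within $Cy^{1/2}$ of a sum of two squares. For $d\geq3$, every positive integer congruent to $1$ modulo $4$ is a sum of three squares. This proves the claim. Thus \eqref{Lambda} holds with $\Lambda_0^{2s_d-2}=C\e^{-1}\mu^{-10}$. By \eqref{norm}, along the solutions in $(ii)$,
\[
\|(u,\pa_tu)\|_s^2\leq CP\e\Lambda_0^{2s-2}\leq CP\mu^{-10}\,\e^{(s_d-s)/(s_d-1)} .
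\]
This tends to $0$ for $s<s_d$, by \eqref{par}. So $(v)$ holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
We first realize $g|_\Theta$ as a hyperbolic set of a symplectic map. Embed the manifold $\mathcal M$ on which $g$ acts in some $\R^l$, and extend $g$ and $g^{-1}$ to smooth maps $g_+,g_-:\R^l\to\R^l$. Apply in succession
\[
(x,y)\mapsto(x,y+g_+(x)),\qquad(x,y)\mapsto(x-g_-(y),y),\qquad(x,y)\mapsto(y,x).
\]
The result is a diffeomorphism of $\R^{2l}$ that equals $g$ on $\mathcal M\times\{0\}$. Compose it with a diffeomorphism that fixes $\mathcal M\times\{0\}$ pointwise and contracts its normal bundle strongly enough. We obtain a diffeomorphism $\hat g$ whose differential over $\Theta$ is block triangular with hyperbolic diagonal blocks. So $\Theta$ is a hyperbolic set of $\hat g$. It is then also a hyperbolic set, contained in $\{p=0\}$, of the symplectic map
\[
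f(q,p):=\big(\hat g(q),\,D\hat g(q)^{-T}p\big).
\]
After conjugation by a dilation, this set lies in the interior of $\B_1$.

By structural stability of hyperbolic sets \cite[Theorem 18.2.1]{KH}, every map sufficiently $C^1$-close to $f$ has a nearby compact invariant set on which it is conjugate to $f|_\Theta$, by a homeomorphism close to the inclusion. Apply Theorem \ref{thm} with $r=1$ and $\delta$ small, and let $\tilde\Theta$ be this set for $\tilde f$. By $(i)$ and $(ii)$, the orbits through $\iota(\tilde\Theta)$ are global and fill a compact invariant set. On it, the flow is the suspension of $\tilde f|_{\tilde\Theta}$ with roof $\mathcal T$. The last assertion follows from $(v)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chaos}]
For large $b$, the area-preserving H\'enon map $(q,p)\mapsto(p,-q+p^2-b)$ has a compact hyperbolic set disjoint from $\{p=0\}$, on which the signs of $p$ along orbits define a conjugacy with the full shift on two symbols \cite{DN}. Rescale this set into the interior of $\B_1$, and apply Theorem \ref{thm} and structural stability as above. For $\delta$ small, items $(ii)$ and $(iv)$ give $(a)$.

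The invariant set so obtained has topological entropy at least $(\log2)/(2\mathcal T_0)$, where $\mathcal T_0=2\pi G/\Lambda$. For fixed $E$, the numbers $P$ and $\mu$ are fixed, while $\Lambda_0$ in \eqref{Lambda} can be arbitrarily large. This proves $(b)$.
\end{proof}

\begin{footnotesize}
\begin{thebibliography}{99}

\bibitem{AP} A. Arosio, S. Panizzi, \emph{On the well-posedness of the Kirchhoff string}, Trans. Amer. Math. Soc. 348 (1996), 305--330.

\bibitem{BGGH} P. Baldi, F. Giuliani, M. Guardia, E. Haus, \emph{Effective chaos for the Kirchhoff equation on tori}, arXiv:2303.00688.

\bibitem{BH1} P. Baldi, E. Haus, \emph{On the existence time for the Kirchhoff equation with periodic boundary conditions}, Nonlinearity 33 (2020), 196--223.

\bibitem{BH2} P. Baldi, E. Haus, \emph{On the normal form of the Kirchhoff equation}, J. Dynam. Differential Equations 33 (2021), 1203--1230.

\bibitem{BH3} P. Baldi, E. Haus, \emph{Longer lifespan for many solutions of the Kirchhoff equation}, SIAM J. Math. Anal. 54 (2022), 306--342.

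\bibitem{BHMP} D. Bambusi, E. Haus, S. Marrocco, M. Procesi, \emph{On the integrability of the Kirchhoff--Pohozaev equation on tori and the classification of its solutions}, arXiv:2609.01891.

\bibitem{BFP} P. Berger, A. Florio, D. Peralta-Salas, \emph{Steady Euler flows on $\R^3$ with wild and universal dynamics}, arXiv:2202.02848.

\bibitem{BT} P. Berger, D. Turaev, \emph{Generators of groups of Hamiltonian maps}, arXiv:2210.14710.

\bibitem{Be} S. Bernstein, \emph{Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles}, Izv. Akad. Nauk SSSR Ser. Mat. 4 (1940), 17--26.

\bibitem{CKV} L. Campos, R. Killip, M. Visan, \emph{Existence and equicontinuity of solutions to the Kirchhoff--Pohozaev wave equation}, arXiv:2608.25047.

\bibitem{DN} R. Devaney, Z. Nitecki, \emph{Shift automorphisms in the H\'enon mapping}, Comm. Math. Phys. 67 (1979), 137--146.

\bibitem{GM} M. Garrido, P. Mart\'in, \emph{Universal dynamics in a family of celestial mechanics models}, arXiv:2610.09966.

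\bibitem{GT} V. Gelfreich, D. Turaev, \emph{Universal dynamics in a neighborhood of a generic elliptic periodic point}, Regul. Chaotic Dyn. 15 (2010), 159--164.

\bibitem{GG} M. Ghisi, M. Gobbino, \emph{Billiards, refraction, and blow-up for Kirchhoff equations}, arXiv:2609.14502.

\bibitem{GGMP} F. Giuliani, M. Guardia, P. Mart\'in, S. Pasquali, \emph{Chaotic-like transfers of energy in Hamiltonian PDEs}, Comm. Math. Phys. 384 (2021), 1227--1290.

\bibitem{GTS} S. Gonchenko, D. Turaev, L. Shilnikov, \emph{Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps}, Nonlinearity 20 (2007), 241--275.

\bibitem{HM} E. Haus, S. Marrocco, \emph{Quasilinear normal form for the Kirchhoff--Poho\v zaev equation}, arXiv:2607.29226.

\bibitem{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

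\bibitem{LX} J. Liu, D. Xiang, \emph{Almost global solutions of Kirchhoff equation}, arXiv:2505.01248.

\bibitem{Po} P. Pol\'a\v cik, \emph{High-dimensional $\omega$-limit sets and chaos in scalar parabolic equations}, J. Differential Equations 119 (1995), 24--53.

\bibitem{Ta1} T. Tao, \emph{On the universality of potential well dynamics}, Dyn. Partial Differ. Equ. 14 (2017), 219--238.

\bibitem{Ta2} T. Tao, \emph{On the universality of the incompressible Euler equation on compact manifolds}, arXiv:1707.07807.

\bibitem{To} F. Torres de Lizaur, \emph{Chaos in the incompressible Euler equation on manifolds of high dimension}, arXiv:2104.00647.

\bibitem{Tu} D. Turaev, \emph{Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps}, Nonlinearity 16 (2003), 123--135.

\end{thebibliography}
\end{footnotesize}

\end{document}
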